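\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gr}{Gr}

\title[Lagrangian fibrations by intermediate Jacobians]{On the classification of Lagrangian fibrations by intermediate Jacobians of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, locally on the base, the Lagrangian fibrations whose fibres are intermediate Jacobians of ten types of Fano varieties. These include cubic threefolds and fivefolds, quartic threefolds, double solids and Gushel--Mukai varieties. In particular, every Lagrangian fibration by intermediate Jacobians of cubic threefolds comes from the hyperplane sections of a cubic fourfold. For $(2,2)$-threefolds in $\PP^2\times\PP^2$ the answer involves an additional integrable system, which we construct. The tools are prepotentials, prolongations and Jacobian rings.
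\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the problem of deciding which families of intermediate Jacobians of Fano varieties are Lagrangian fibrations. Here a \emph{Lagrangian fibration} is a proper holomorphic submersion $\pi:\mathcal Y\to B$ from a holomorphic symplectic manifold, with connected Lagrangian fibres. The base may be a small ball.

Donagi and Markman showed that the smooth hyperplane sections of a cubic fourfold give such a fibration \cite[Example 8.22]{DM}. It was compactified to a hyperk\"ahler manifold in \cite{LSV}. The question of finding other examples is discussed in \cite[\S1.1]{IM2}, and several are now known. They are given by the Fano threefolds containing a fixed anticanonical K3 surface \cite{Be,IM1,M2}, by the cubic or Gushel--Mukai fivefolds containing a fixed fourfold \cite{IM2,IM3}, and by the quadric sections of a cubic fourfold \cite{IM2}.

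All these results are constructions. The converse problem has been studied for Jacobians of curves, where one looks for a symplectic surface containing the curves (see \cite{Hu}, \cite{M1} and \cite[\S3.5]{Sa}). To our knowledge it has remained open for the intermediate Jacobians above, even for cubic threefolds.

Our purpose is to solve it for the varieties in the following table. Each is a smooth hypersurface $X_F=\{F=0\}\in|L|$ in the smooth locus of a variety $P$ of dimension $2n$. We put $M=K_P+nL$ and $g=\dim JX_F$.

\begin{center}
\begin{tabular}{rllccc}
 & & $P$ & $L$ & $M$ & $g$\\ \hline
1 & cubic threefold & $\PP^4$ & 3 & 1 & 5\\
2 & cubic fivefold & $\PP^6$ & 3 & 2 & 21\\
3 & quartic threefold & $\PP^4$ & 4 & 3 & 30\\
4 & sextic double solid & $\PP(1^4,3)$ & 6 & 5 & 52\\
5 & double Veronese cone & $\PP(1^3,2,3)$ & 6 & 4 & 21\\
6 & quartic double solid & $\PP(1^4,2)$ & 4 & 2 & 10\\
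7 & Gushel--Mukai fivefold & $\Gr(2,5)$ & 2 & 1 & 10\\
8 & three quadrics in $\PP^{2r}$, $r\ge3$ & $\PP^2\times\PP^{2r}$ & $(1,2)$ & $(r-2,1)$ & $(2r+1)(r-1)$\\
9 & $(2,3)$-threefold & smooth $Q\subset\PP^5$ & 3 & 2 & 20\\
10 & $(2,2)$-threefold & $\PP^2\times\PP^2$ & $(2,2)$ & $(1,1)$ & 9
\end{tabular}
\end{center}

In type 9, $Q$ is a quadric. In type 8 we use the Cayley trick: the smooth intersection $\{Q_1=Q_2=Q_3=0\}$ is replaced by the hypersurface $\sum y_iQ_i=0$, which has the same intermediate Jacobian.

Residues give a surjection $H^0(M)\to H^{n,n-1}(X_F)$. Choose a subspace $H\subset H^0(M)$ on which it is bijective, and sections $G_k\in H^0(L-kM)$ for $k\geq1$. For $p\in H$ near $0$, set
\begin{equation}\label{sections}
F_p=F+G_1p+G_2p^2+\cdots.
\end{equation}
The sum is finite. The varieties $X_{F_p}$ are the sections $t=p$ of a fixed hypersurface in the total space of $M$. Their intermediate Jacobians form a Lagrangian fibration (Lemma \ref{closed}), which we call a \emph{system of sections}. Our main result says that there are no others.

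\begin{thm}\label{main}
Fix one of the types 1--8. Let $\pi:\mathcal Y\to B$ be a Lagrangian fibration each of whose fibres is isomorphic, as a complex torus, to the intermediate Jacobian of a variety of that type. Then, near every point of a dense open subset of $B$, $\pi$ is isomorphic as a Lagrangian fibration to a system of sections.
\end{thm}

No compactness, algebraicity or generality assumption is made. Explicitly, the fibres are locally the intermediate Jacobians of the following varieties.
\begin{itemize}
\item In type 1, the hyperplane sections of a cubic fourfold with at most isolated singularities.
\item In type 2, the cubic fivefolds containing a fixed cubic fourfold.
\item In types 3, 4, 5, and in type 8 with $r=3$, the threefolds containing a fixed anticanonical surface, possibly singular.
\item In types 6 and 7, the hypersurfaces $F+G_1p+G_2p^2=0$, where $G_2\in\CC$.
\end{itemize}
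The constant family, with all $G_k=0$, is also allowed in each case. In type 8 with $r\ge4$ it is the only possibility, so every such Lagrangian fibration is isotrivial.

In the last two types one more parameter appears.

\begin{thm}\label{main2}
Theorem \ref{main} holds in types 9 and 10 if systems of sections are replaced by the following families, all of which are Lagrangian fibrations.
\begin{enumerate}
\item In type 9, the threefolds $\{Q+\varepsilon p=C+\ell p=0\}\subset\PP^5$. Here the cubic $C$, the linear form $\ell$ and $\varepsilon\in\CC$ are fixed, and the quadric $p$ varies.
\item In type 10, the families \eqref{verra} of Section \ref{last}.
\end{enumerate}
\end{thm}

For $\varepsilon\neq0$ the first family consists of the quadric sections of the cubic fourfold $C-\varepsilon^{-1}\ell Q=0$, as in \cite{IM2}. We have not found the second one in the literature.

The main obstacle is that the Lagrangian condition is an overdetermined nonlinear equation. It says that the Hessian of a function takes values in the period locus $Z$, and its compatibility conditions involve the second fundamental form of $Z$ and higher derivatives. We avoid computing these. The Jacobian ring bounds the freedom in each Taylor coefficient of a solution, and we show that the families above attain the bound. This is Cartan's method of prolongation, whose first step is close to Donagi's symmetrizer construction \cite{Do}. The lowest coefficient is the Donagi--Markman cubic. For a cubic threefold with an anticanonical surface, that cubic is related to the Jacobian ring in \cite{AGG}.

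The paper is organized in four further sections. Section 2 recalls residues and Jacobian rings. Section 3 translates the problem into one about prepotentials. In Section 4 we compute the prolongations and prove Theorem \ref{main}. Section 5 treats types 9 and 10.

\section{Residues and Jacobian rings}

We collect here the facts that we need from \cite{Gf}, \cite{CG} and \cite{Gr}. Let $U\subset H^0(L)$ be the open set of those $F$ for which $X=X_F$ is smooth and avoids the singular points of $P$. In all ten types $H^{2n-1}(X,\CC)=H^{n,n-1}\oplus H^{n-1,n}$.

For $s\in H^0(K_P+jL)$, write $[s/F^j]\in H^{2n-1}(X,\CC)$ for the residue of $s/F^j$. For $j=n$ it lies in $H^{n,n-1}$. Its Gauss--Manin derivative in the direction $G\in H^0(L)$ is
\begin{equation}\label{GM}
\nabla_G[s/F^j]=-j\,[Gs/F^{j+1}].
\end{equation}

Suppose that $P$ is smooth, and let $\Sigma$ be the bundle of differential operators of order at most one on $L$. For a line bundle $N$ put
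\[
J(N)=\{DF\mid D\in H^0(\Sigma(N-L))\},\qquad R(N)=H^0(N)/J(N).
\]
On projective space these are the graded pieces of the usual Jacobian ideal and ring. On a weighted projective space we take the usual ones as the definition.

The Hodge component of type $(2n-j,j-1)$ of $[s/F^j]$ is a nonzero constant times $s\,e^{j-1}$, where $e\in H^1(X,T_X(-L))$ is the class of the normal bundle sequence. Hence a nonzero multiple $\rho$ of the linear form $s\mapsto\int_Xs\,e^{2n-1}$ on $H^0(2M+L)$ satisfies
\begin{equation}\label{pairing}
\big\langle[p/F^n],[s/F^{n+1}]\big\rangle=\rho(ps),\qquad \rho(J(2M+L))=0.
\end{equation}
By \eqref{GM}, the differential of the period map in the direction $G$ is, up to a constant, the symmetric form
\begin{equation}\label{ivhs}
(p,q)\longmapsto\rho(Gpq),\qquad p,q\in H^0(M).
\end{equation}
We measure the failure of duality by
\[
\kappa(N)=\dim\ker\big(R(N)\to H^0(2M+L-N)^*,\quad s\mapsto\rho(s\,\cdot\,)\big).
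\]

Assume again that $P$ is smooth. Since $X$ is smooth, the map $\Sigma\to L$, $D\mapsto DF$, is onto, with kernel $\cT=T_P(-\log X)$. Put
\[
\cT_j(N)=\textstyle\bigwedge^j\cT\,(N-jL),\qquad
\cK_j(N)=\bigwedge^j\Sigma\,(N-jL)\cong\bigwedge^{2n+1-j}\Sigma^*\,(N-jL-K_P).
\]
We call $N-jL-K_P$ the \emph{twist} of $\cK_j(N)$. The Koszul complex breaks into exact sequences
\begin{equation}\label{koszul}
0\to\cT_j(N)\to\cK_j(N)\to\cT_{j-1}(N)\to0.
\end{equation}
Their connecting maps are cup products with a class which restricts to $e$. Up to a nonzero constant, their composition
\[
H^0(N)\to H^1(\cT_1(N))\to\cdots\to H^{2n}(\cT_{2n}(N))=H^0(2M+L-N)^*
\]
is $s\mapsto\rho(s\,\cdot\,)$. This is Green's construction of Macaulay duality. It gives the following criteria.

\begin{lem}\label{criteria}
Let $P$ be one of the smooth varieties in the table.
\begin{enumerate}
\item[(a)] $\kappa(N)\le\sum_{j=2}^{2n}h^{j-1}(\cK_j(N))$.
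\item[(b)] If $H^j(\cK_j(M))=0$ for $1\le j\le n-1$, then $H^0(M)\to H^{n,n-1}(X)$ is onto.
\item[(c)] If $H^{j-2}(\cK_j(N))=0$ for $2\le j\le 2n+1$, then no nonzero section of $\Sigma(N-L)$ kills $F$.
\end{enumerate}
\end{lem}

\begin{proof}
The first connecting map has kernel $J(N)$. The kernel of the $j$-th is a quotient of $H^{j-1}(\cK_j(N))$, and its cokernel embeds in $H^j(\cK_j(N))$. This gives (a). In (b) it shows that $H^0(M)$ surjects onto $H^{n-1}(\cT_{n-1}(M))=H^{n-1}(\Omega_P^{n+1}(\log X))$. This group surjects onto $H^{n-1}(\Omega^n_X)$ because $P$ has no odd cohomology. In (c), the sequences \eqref{koszul} embed $H^0(\cT_1(N))$ in $H^{2n}(\cT_{2n+1}(N))=0$.
\end{proof}

The cohomology of $\cK_j(N)$ is computed from the sequences
\begin{equation}\label{atiyah}
0\to\Omega^i_P\to\textstyle\bigwedge^i\Sigma^*\to\Omega_P^{i-1}\to0,
\end{equation}
whose connecting maps are cup product with $c_1(L)$, up to a nonzero constant.

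\section{Prepotentials}

We recall the local description of Lagrangian fibrations from \cite[\S7]{DM} (see also \cite{Fr}). Let $\pi:\mathcal Y\to B$ be one, over a ball centred at $b$. Put $\Gamma=H^1(\mathcal Y_b,\mathbb Z)$ and $V=\Gamma\otimes\CC$. Contraction with the symplectic form defines a closed $V$-valued holomorphic $1$-form $\alpha$ on $B$. It maps each tangent space isomorphically onto $H^{1,0}$ of the corresponding fibre.

Conversely, take a family of abelian varieties over $B$ and a form $\alpha$ with these properties. The periods of $\alpha$ form a lattice of Lagrangian sections of $T^*B$. The quotient of $T^*B$ by this lattice is a Lagrangian fibration with the given fibres. If $\alpha$ comes from $\pi$, the quotient is isomorphic to $\pi$ locally over $B$.

Write $\alpha=d\lambda$ with $\lambda(b)=0$. Then $\lambda$ embeds the germ $(B,b)$ in $V$, and its image determines the germ of $\pi$.

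\begin{lem}\label{closed}
The intermediate Jacobians of the family \eqref{sections} form a Lagrangian fibration.
\end{lem}

\begin{proof}
Write $p=\sum u_ip_i$ in a basis of $H$, and take $\alpha=[dp/F_p^n]=\sum[p_i/F_p^n]\,du_i$. Near $0$ it maps the tangent spaces isomorphically onto $H^{n,n-1}(X_{F_p})$. By \eqref{GM},
\[
\nabla_{\partial/\partial u_j}[p_i/F_p^n]=-n\Big[p_ip_j\sum_k kG_kp^{k-1}\Big/F_p^{n+1}\Big].
\]
This is symmetric in $i$ and $j$, so $\alpha$ is closed.
\end{proof}

Now fix $F\in U$, take $V=H^{2n-1}(X_F,\CC)$, and identify $H$ with $H^{n,n-1}(X_F)$. A Lagrangian complement for the intersection form gives $V=H\oplus H^*$. The Lagrangian subspaces near $H$ are then parametrized by $\Sym^2H^*$. We shall see in Proposition \ref{rings} that the period map has constant rank near $F$. So it maps the germ $(U,F)$ onto a germ of submanifold $(Z,0)\subset\Sym^2H^*$.

Suppose that the periods of $\pi$ lie in $Z$, with $b$ mapping to $0$. Then $\lambda(B)$ is a Lagrangian submanifold of $V$ tangent to $H$. It is therefore the graph of $df$ for a unique germ of function $f=f_3+f_4+\cdots$ on $H$, with $f_k$ homogeneous of degree $k$. This is the \emph{prepotential} of $\pi$. It determines the germ of $\pi$, and it satisfies
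\begin{equation}\label{pde}
\Hess f(z)\in Z\quad\text{for all $z$ near $0$}.
\end{equation}
The map $z\mapsto\Hess f_3(z)$ is the differential at $b$ of the period map of $\pi$.

Let $T=T_0Z$, and let $I=T^\perp\subset\Sym^2H$ be the conormal space. For $k\ge3$ define the prolongation
\[
T^{(k)}=\{\varphi\in\Sym^kH^*\mid\Hess\varphi(z)\in T\text{ for all }z\}=(I\cdot\Sym^{k-2}H)^\perp .
\]

\begin{lem}\label{unique}
If two solutions $f,f'$ of \eqref{pde} agree in degrees less than $k$, then $f'_k-f_k\in T^{(k)}$.
\end{lem}

\begin{proof}
Let $h$ be a holomorphic function vanishing on $Z$. Both Hessians are $O(|z|)$, and their difference is $O(|z|^{k-2})$. Hence
\[
0=h(\Hess f'(z))-h(\Hess f(z))=dh_0\big(\Hess(f'_k-f_k)(z)\big)+O(|z|^{k-1}).
\]
The first term on the right is homogeneous of degree $k-2$, so it vanishes.
\end{proof}

The next lemma computes the effect of the coefficient $G_k$. The factors $\mu,\mu'$ are equal to $1$ except in type 10.

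\begin{lem}\label{vary}
Let $F_p,F_p'$ be holomorphic families in $U$, parametrized by $p\in H$ near $0$, with $F_0=F'_0=F$. Suppose that $\alpha=\mu(p)[dp/F_p^n]$ and $\alpha'=\mu'(p)[dp/F_p'^{\,n}]$ are closed, where $\mu,\mu'$ are holomorphic and $\mu(0)=1$. Assume that, for some $k\ge1$ and $G\in H^0(L-kM)$,
\[
F'_p=F_p+Gp^k+O(|p|^{k+1}),\qquad\mu'=\mu+O(|p|^{k+1}).
\]
Then the prepotentials satisfy
\[
f'(p)-f(p)=c_k\,\rho(Gp^{k+2})+O(|p|^{k+3}),
\]
where $c_k\ne0$ depends only on $k$ and $n$.
\end{lem}

\begin{proof}
By \eqref{GM}, $\alpha'-\alpha=-n[Gp^kdp/F^{n+1}]+O(|p|^{k+1})$. Integrating,
\[
\lambda'-\lambda=-\tfrac n{k+1}\,[Gp^{k+1}/F^{n+1}]+O(|p|^{k+2}).
\]
Write $\lambda=(z,df(z))$ and $\lambda'=(z',df'(z'))$. Then $z'=p+O(|p|^2)$ and $z'-z=O(|p|^{k+1})$. Since $\Hess f(0)=0$, we get $df(z')-df(z)=O(|p|^{k+2})$. So $(df'-df)(z')$ is the $H^*$-component of $\lambda'-\lambda$, up to $O(|p|^{k+2})$. By \eqref{pairing}, the leading term of this component is $q\mapsto\pm\frac n{k+1}\rho(Gp^{k+1}q)$. Integrating again gives the statement.
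\end{proof}

\section{Prolongations and proof of the main Theorem}

The following proposition contains the information on the ten types that the proof requires.

\begin{prop}\label{rings}
In each type, and for every $F\in U$, the following hold.
\begin{enumerate}
\item[(i)] The residue map $H^0(M)\to H^{n,n-1}(X_F)$ is onto.
\item[(ii)] The maps $\Sym^kH^0(M)\to R(kM)$ are onto. For $k\ge3$ the kernel is generated by the kernel for $k=2$.
\item[(iii)] $\kappa(kM)=0$ for all $k\ge3$, except that in types 9 and 10 we only claim $\kappa(3M)\le1$ for $k=3$.
\item[(iv)] The period map has constant rank near $F$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with two reductions, valid once (i) and (ii) are known.

It suffices to check (iii) up to the first $k\ge3$ with $H^0(L-(k-2)M)=0$. Indeed, for that $k$ it gives $R(kM)=0$, and the later pieces vanish by (ii).

By \eqref{ivhs}, the rank of the period map at $F$ is
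\begin{equation}\label{rank}
h^0(L)-\dim J(L)-\kappa(L).
\end{equation}
This rank and $\dim J(L)$ are both lower semicontinuous in $F$. So (iv) follows whenever $\kappa(L)=0$ on $U$.

\smallskip
\emph{Types 1--6.} By \cite{Gf} and \cite{St}, residues identify $R(M)$ with $H^{n,n-1}$ and $R(M+L)$ with $H^{n-1,n}$. This gives (i), and $\rho\neq0$ by Poincar\'e duality. The Jacobian ring is an Artinian complete intersection with socle $R(2M+L)$. By Macaulay duality all the numbers $\kappa(N)$ vanish.

It remains to prove (ii). In types 4--6, completing the square eliminates the last variable from the Jacobian ring. Except in type 5, that ring is then a standard graded polynomial ring modulo forms of degree $\deg L-1\le2\deg M$. Since Veronese rings are quadratic, (ii) follows.

In type 5 we have a quotient of $S=\CC[x_0,x_1,x_2,y]$, with $\deg y=2$, by forms of degrees $4$ and $5$. The ring $\bigoplus S_{2k}$ is that of the cone over the Veronese surface. It is quadratic, hence so is its Veronese subring $\bigoplus S_{4k}$. Every monomial of odd degree at least $3$ has a divisor of degree $3$. So the Jacobian ideal in this subring is generated in weighted degrees $4$ and $8$, as required.

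\smallskip
\emph{Statement (ii) in types 7--10.} The ring $\bigoplus H^0(kM)$ is quadratic, since $P$ is rational homogeneous and $M$ is ample. We must show that $J(kM)=J(2M)\cdot H^0((k-2)M)$ for $k\ge3$.

In types 7 and 9, the representation $H^0(T_P(t))$ is irreducible for $t\ge0$ by the Borel--Weil theorem. It follows that $H^0(\Sigma)\otimes H^0(\cO(t))\to H^0(\Sigma(t))$ is onto. So $J(kM)$ is generated by $J(L)$, and $2M-L$ is effective. In types 8 and 10, $\Sigma$ is the quotient by $\cO$ of the sum of line bundles spanned by the partial derivatives, and $H^1(kM-L)=0$. So $J(kM)$ is generated by the partial derivatives of $F$, whose bidegrees are at most that of $2M$.

For the other statements we use Lemma \ref{criteria}, the sequences \eqref{atiyah} and Bott's theorem \cite{Bo}.

\smallskip
\emph{Type 7.} On $\Gr(2,5)$, the only nonzero groups $H^q(\Omega^i(t))$ with $0<q<6$ and $t\ne0$ are
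\[
H^1(\Omega^3(2)),\quad H^1(\Omega^4(3)),\quad H^5(\Omega^3(-2)),\quad H^5(\Omega^2(-3)).
\]
Each has dimension $5$. We have $\cK_j(kM)=\bigwedge^{7-j}\Sigma^*(k+5-2j)$, and (i) follows at once.

For $k=3,4,5$, none of these four groups contributes to Lemma \ref{criteria}(a). The twist is zero for $(k,j)=(3,4)$ and $(5,5)$. In the first case, $H^3(\bigwedge^3\Sigma^*)$ is the cokernel of $H^{2,2}\to H^{3,3}$. It is zero by hard Lefschetz, as both spaces have dimension $2$. In the second case $H^4(\bigwedge^2\Sigma^*)=0$. This proves (iii).

For $k=2$ we get $\kappa(L)\le5$. Since $h^0(L)=50$ and $h^0(\Sigma)=25$, the rank \eqref{rank} is at least $20$. On the other hand, $JX$ depends only on the $\mathrm{PGL}_6$-orbit of the Lagrangian subspace of $\bigwedge^3\CC^6$ attached to $X$ \cite[Theorem 1.1 and \S6]{DK}. These orbits have $20$ moduli. So the rank is at most $20$ generically, hence everywhere. This proves (iv).

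\smallskip
\emph{Type 8.} Recall the cohomology of $\Omega^i(t)$ on $\PP^s$. For $t>0$ there is only $H^0$, nonzero exactly when $t>i$. For $t=0$ there is only $H^i$. For $t<0$ there is only $H^s$, nonzero exactly when $t<i-s$. We combine this with the K\"unneth formula.

The twist of $\cK_j(kM)$ is
\[
(a,b)=\big(k(r-2)+3-j,\ k+2r+1-2j\big),
\]
and the forms occurring in \eqref{atiyah} have degrees $2r+3-j$ and $2r+2-j$. For $k=1$ and $j\le r$ the twist is ample, which gives (i).

Let $k=3$, and consider $H^{j-1}(\cK_j(3M))$ for $2\le j\le2r+2$.
\begin{itemize}
\item If $j\le r+1$, the twist is ample and the group vanishes.
\item If $j=r+2$, then $a>0=b$. The group is the cokernel of the surjection
\[
H^0(\cO_{\PP^2}(a))\otimes H^{r,r}(\PP^{2r})\to H^0(\cO_{\PP^2}(a))\otimes H^{r+1,r+1}(\PP^{2r}).
\]
\item If $j\ge r+3$, then $b<0$. A nonzero contribution of $\Omega^i_{\PP^{2r}}(b)$ requires $b<i-2r\le3-j$. This forces $j=2r+2$ and $i=1$. The other K\"unneth factor is then $H^1(\cO_{\PP^2}(a))=0$.
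\end{itemize}
So $\kappa(3M)=0$, which suffices for $r\ge4$. For $r=3$ and $k=4$ the twist is $(7-j,11-2j)$. It is ample for $j\le5$. For $6\le j\le8$ we have $3-j\le b<0$, so there is no cohomology. This proves (iii).

The twist of $\cK_j(L)$ is $(4-j,2r+3-2j)$, and its second entry is odd. If that entry is positive, a class of degree $j-1$ requires $j\le3$, and then the twist is ample. If it is negative, such a class requires $j\ge2r+1$. Then both entries are negative, and there is only $H^{2r+2}$. Hence $\kappa(L)=0$.

\smallskip
\emph{Type 9.} On the four-dimensional quadric, the only nonzero groups $H^q(\Omega^i(t))$ with $0<q<4$ and $t\neq0$ are $H^1(\Omega^3(2))$ and $H^3(\Omega^1(-2))$. Both have dimension one. The twist of $\cK_1(M)$ is $3$, which gives (i). For $N=L$, $3M$ and $4M$, the twists of $\cK_2,\cK_3,\cK_4$ are respectively
\[
(1,-2,-5),\qquad(4,1,-2),\qquad(6,3,0).
\]
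As $H^3(\Sigma^*)=0$, the only contribution to Lemma \ref{criteria}(a) is $H^3(\Omega^1(-2))$, for $N=3M$. Thus $\kappa(L)=\kappa(4M)=0$ and $\kappa(3M)\le1$.

\smallskip
\emph{Type 10.} Here $\cK_j(kM)=\bigwedge^{5-j}\Sigma^*(t,t)$ with $t=k+3-2j$. If $t\ne0$ there is no cohomology in degrees $1,2,3$. This gives (i) and $\kappa(L)=\kappa(4M)=0$. For $k=3$ the only contribution is $H^2(\bigwedge^2\Sigma^*)$. It is the cokernel of $H^{1,1}\to H^{2,2}$, of dimension one. For $k=5$ the only possible contribution is $H^3(\Sigma^*)=0$.
\end{proof}

\begin{prop}\label{prolong}
For $k\ge3$, the polynomials $p\mapsto\rho(Gp^k)$, with $G\in H^0(L-(k-2)M)$, fill the space $T^{(k)}$. The only possible exception is $k=3$ in types 9 and 10, where they form a subspace of codimension at most one.
\end{prop}

\begin{proof}
These polynomials lie in $T^{(k)}$ by \eqref{ivhs}. Conversely, Proposition \ref{rings}(i) lets us regard $\varphi\in T^{(k)}$ as a linear form on $\Sym^kH^0(M)$. By \eqref{pairing} and \eqref{ivhs}, the kernel of $\Sym^2H^0(M)\to R(2M)$ maps into $I$. So $\varphi$ factors through $R(kM)$, by Proposition \ref{rings}(ii). The forms $\rho(G\,\cdot\,)$ have codimension $\kappa(kM)$ in $R(kM)^*$, and we conclude by Proposition \ref{rings}(iii).
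\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to \eqref{pde}. This step is valid in all ten types. Let $B'\subset B$ be a ball, with lattice $\Gamma$ and period map $\phi:B'\to\Gr(g,\Gamma\otimes\CC)$. By Proposition \ref{rings}(iv), $U$ is covered by countably many open sets on which its period map is a submersion onto a locally closed submanifold. Transport these submanifolds by all isomorphisms of their lattices with $\Gamma$. We obtain countably many submanifolds $Z_\nu$ whose union contains $\phi(B')$.

The sets $\phi^{-1}(Z_\nu)$ are locally closed, so by Baire's theorem one of them has an interior point. As $B'$ is arbitrary, such interior points form a dense open subset of $B$. Let $b$ be one of them, and choose $F$ in the corresponding open subset of $U$ with period point $\phi(b)$. The germ of $\pi$ at $b$ is then given by a solution $f$ of \eqref{pde}.

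We now choose $G_1,G_2,\dots$ in turn. Suppose that the system of sections defined by $G_1,\dots,G_{k-1}$ has a prepotential $f'$ which agrees with $f$ in degrees at most $k+1$. For $k=1$ this holds with $f'=0$. By Lemma \ref{unique} and Proposition \ref{prolong},
\[
f_{k+2}(p)-f'_{k+2}(p)=c_k\,\rho(G_kp^{k+2})
\]
for some $G_k\in H^0(L-kM)$. By Lemma \ref{vary}, adding $G_kp^k$ makes the prepotentials agree in degrees at most $k+2$.

For large $k$ we have $H^0(L-kM)=0$, so the family no longer changes. The resulting system of sections has the same prepotential as $\pi$, and the two germs of Lagrangian fibrations are isomorphic.
\end{proof}

\begin{rem}
Every Gushel--Mukai threefold has the same intermediate Jacobian as a fivefold of type 7 \cite{DK}. Every prime Fano threefold of degree $14$ has that of a cubic threefold \cite{IP}. So our theorems apply to the nine families of Fano threefolds of Picard rank one whose general intermediate Jacobian is neither zero nor the Jacobian of a curve. Within these families, we do not treat the fibrations lying entirely in one of two special loci: the double covers of a quadric threefold, and the $(2,3)$-threefolds contained in a singular quadric.
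\end{rem}

\section{$(2,3)$-threefolds and $(2,2)$-threefolds}\label{last}

In both types we construct a family whose cubic $f_3$ is not of the form $\rho(Gp^3)$. By Proposition \ref{prolong}, one such cubic is all that can be missing.

\begin{proof}[Proof of Theorem \ref{main2} in type 9]
Let $F=C|_Q$, and lift $H$ to a complement of $\CC Q$ in the space of quadrics. Let $\Omega$ generate $H^0(K_{\PP^5}(6))$. Define $\alpha$ as the double residue of
\[
\frac{dp\;\Omega}{(Q+\varepsilon p)(C+\ell p)^2}.
\]
Taking first the residue along the quadric, we see that $\alpha$ has values in $H^{2,1}$ and equals $[dp/F^2]$ at $p=0$. The integrand has the form $\Psi(x,p(x))\,dp(x)$, so $\alpha$ is closed as in Lemma \ref{closed}. Nearby quadrics are projectively equivalent, so the periods lie in $Z$. The cubic $f_3$ is the differential of the period map, and therefore depends linearly on $(\varepsilon,\ell)$.

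We claim that $f_3\ne0$ when $\varepsilon=1$. Replacing $C$ by $C-\ell Q$, we may assume that $\ell=0$. Suppose that $f_3=0$, and let $A\in\mathfrak{gl}_6$. The first order deformation $(Q+tAQ,C)$ has constant periods, and it is equivalent to $(Q,C-tAC)$. Since $\kappa(L)=0$, we get
\[
AC|_Q\in J(L)=(\mathfrak{so}(Q)\oplus\CC)\,C|_Q .
\]
Thus the space of those $A$ for which $Q$ divides $AC$ surjects onto $\mathfrak{gl}_6/(\mathfrak{so}(Q)\oplus\CC)$. Its dimension is at least $20$. As $AC/Q$ is a linear form, the space $\mathfrak a=\{A\mid AC=0\}$ has dimension at least $14$.

On the other hand, the cubic fourfold $\{C=0\}$ is smooth along the ample divisor $X_F$. So it has isolated singularities, and it has a smooth hyperplane section. The elements of $\mathfrak a$ preserving this hyperplane form a subspace of codimension at most $5$. They vanish on the hyperplane, because the partial derivatives of a smooth cubic have no linear syzygy. Hence $\dim\mathfrak a\le5+6=11$, a contradiction.

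By the claim, Lemma \ref{vary} and Proposition \ref{prolong}, the cubics of our families fill $T^{(3)}$. Moreover $T^{(k)}=0$ for $k\ge4$. By Lemma \ref{unique}, every solution of \eqref{pde} is the prepotential of one of these families.
\end{proof}

We turn to type 10. The description of the conormal space $I$ by the bigraded Jacobian ring appears for these threefolds in \cite{CFNP}. The formula below is modelled on their relation with Lagrangian subspaces of $\bigwedge^3\CC^6$ (see \cite{IKKR}), but the proofs do not use that relation.

Let $x,y\in\CC^3$ be the coordinates, and let $z$ now denote the matrix $(x_iy_j)$. Write $\langle\,,\rangle$ for the standard bilinear forms on $\mathrm{Mat}_3$ and on $\CC\oplus\mathrm{Mat}_3$. We identify $u\in\mathrm{Mat}_3$ with $p=\langle u,z\rangle\in H=H^0(M)$. The matrix
\[
\Theta=\tfrac12\big(\partial^2F/\partial x_i\partial y_j\big)
\]
equals $qz$ for a symmetric endomorphism $q$ of $\mathrm{Mat}_3$, and $F=\frac12\langle qz,z\rangle$.

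Fix $\ell\in H^0(M)=\mathrm{Mat}_3$ and $\varepsilon,\gamma\in\CC$. Define symmetric endomorphisms $\Pi$ and $D_u$ of $\CC\oplus\mathrm{Mat}_3$ by $\Pi=\left(\begin{smallmatrix}\varepsilon&\ell\\ \ell&q\end{smallmatrix}\right)$ and, for $\hat\eta=(\eta_0,\eta)$,
\begin{equation}\label{D}
\tfrac12\langle D_u\hat\eta,\hat\eta\rangle=\frac{\det(\eta+\eta_0u)-\det\eta}{\eta_0}
=\langle u,\cof\eta\rangle+\eta_0\langle\cof u,\eta\rangle+\eta_0^2\det u .
\end{equation}
Here $\cof$ is the matrix of cofactors. With $\hat z=(p,z)$ and $u$ near $0$, set
\begin{equation}\label{verra}
F_u=\tfrac12\big\langle(1-\gamma\Pi D_u)^{-1}\Pi\hat z,\hat z\big\rangle,\qquad
\mu(u)=\det(1-\gamma\Pi D_u)^{-1/2},
\end{equation}
with $\mu(0)=1$. For $\gamma=0$ this is the system of sections $F+\ell p+\frac\varepsilon2p^2$. In general,
\begin{equation}\label{first}
F_u=F+\ell p+\gamma\langle u,\cof\Theta\rangle+O(|u|^2).
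\end{equation}

\begin{lem}\label{verraclosed}
The form $\alpha=\mu(u)[dp/F_u^2]$ is closed. Hence the intermediate Jacobians of the family \eqref{verra} form a Lagrangian fibration.
\end{lem}

\begin{proof}
Let $\xi$ be a matrix with columns $\xi_1,\xi_2,\xi_3$. Put $c=\cof\xi$ and $\psi=\langle\xi,z\rangle$. The third column of $c$ is $c_3=\xi_1\times\xi_2$, so
\begin{equation}\label{cross}
x\times c_3=(x\cdot\xi_2)\,\xi_1-(x\cdot\xi_1)\,\xi_2 .
\end{equation}
Here $x\cdot\xi_j=\partial\psi/\partial y_j$. Similar formulas hold for the other columns and for the rows. Moreover,
\[
z_{ij}c_{kl}-z_{kl}c_{ij}=y_j(x_ic_{kl}-x_kc_{il})+x_k(y_jc_{il}-y_lc_{ij}).
\]
It follows that, for any two pairs of indices $a,b$, we can write
\[
z_bc_a-z_ac_b=v_\xi(\psi),
\]
where $v_\xi\in\mathfrak{gl}_3\oplus\mathfrak{gl}_3$ is a linear vector field on $\CC^3\times\CC^3$ depending linearly on $\xi$. Regard both sides as linear forms in $z$, and evaluate them at $z=c$. The left side gives $0$, and the right side gives $(\dv v_\xi)\det\xi$. Hence $\dv v_\xi=0$.

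Assume first that $\Pi$ is real and positive definite. Take $\xi=\eta+\eta_0u$ and
\[
W=-\tfrac12\langle\Pi^{-1}\hat\eta,\hat\eta\rangle+\tfrac\gamma2\langle D_u\hat\eta,\hat\eta\rangle+\langle\hat\eta,\hat z\rangle .
\]
Only the last term, which equals $\psi$, depends on $x$ and $y$. Write $\partial_a=\partial/\partial u_a$. By \eqref{D}, $\partial_aW=\eta_0z_a+\gamma c_a$. Therefore
\[
\partial_a(z_be^W)-\partial_b(z_ae^W)=\gamma\,(z_bc_a-z_ac_b)\,e^W=\gamma\dv(e^Wv_\xi).
\]

Integrate over $\hat\eta\in\mathbb R^{10}$, for $u$ small. The Gaussian integral of $e^W$ is $\mu e^{F_u}$, up to a factor depending only on $\Pi$. Since $v_\xi$ is linear in $\hat\eta$, the integral of $e^Wv_\xi$ is the same multiple of $\mu e^{F_u}\bar v$. Here $\bar v$ is the value of $v_\xi$ at the critical point $\hat\eta=(1-\gamma\Pi D_u)^{-1}\Pi\hat z$. It is a polynomial vector field which raises bidegrees by $(1,1)$. Dividing by $e^{F_u}$ and separating the bidegrees $(1,1)$ and $(3,3)$, we obtain
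\[
z_b\partial_a\mu-z_a\partial_b\mu=\gamma\mu\dv\bar v,\qquad
z_b\partial_aF_u-z_a\partial_bF_u=\gamma\,\bar v(F_u).
\]
These identities are analytic in $\Pi$, so they hold for every complex symmetric $\Pi$.

By \eqref{GM}, they give
\[
d\alpha(\partial_a,\partial_b)=\gamma\mu\,\big([\dv\bar v/F_u^2]-2[\bar v(F_u)/F_u^3]\big).
\]
The class in parentheses is the residue of $\dv(\bar v/F_u^2)\,\Omega$, where $\Omega$ generates $H^0(K_P(3,3))$. This form equals $d(\iota_{\bar v}\Omega/F_u^2)$, so its residue is zero.
\end{proof}

\begin{lem}\label{new}
If $\gamma\ne0$, then the cubic $f_3$ of the family \eqref{verra} is nonzero, for every $\ell$.
\end{lem}

\begin{proof}
Suppose that $f_3=0$. Since $\kappa(L)=0$, the linear term of \eqref{first} lies in $J(L)$ for every $u$. So
\[
(\cof\Theta)_{i3}=-\gamma^{-1}\ell\,x_iy_3+A_iF,\qquad A_i\in H^0(\Sigma),\quad i=1,2,3 .
\]
Put $A=(A_1,A_2,A_3)$ and take the vector product with $x$. Apply \eqref{cross} to $\xi=\Theta$, noting that $x\cdot\Theta_j=F_{y_j}$ by Euler's formula. We find that the operators
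\[
s_i=\Theta_{i1}\partial_{y_2}-\Theta_{i2}\partial_{y_1}-(x\times A)_i\in H^0(\Sigma(1,0))
\]
kill $F$.

Now apply Lemma \ref{criteria}(c) with $N=\cO(3,2)$. The twists of $\cK_2,\dots,\cK_5$ are
\[
(2,1),\quad(0,-1),\quad(-2,-3),\quad(-4,-5).
\]
The bundles $\Omega_P^3(2,1)$ and $\Omega_P^2(2,1)$ have no sections. The second twist gives no cohomology in degrees below $2$, and the last two give only $H^4$. Hence all the $s_i$ vanish. Then
\[
0=\sum x_is_i=F_{y_1}\partial_{y_2}-F_{y_2}\partial_{y_1}.
\]
So $F_{y_1}=F_{y_2}=0$, contradicting the smoothness of $X_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} in type 10]
Let $f$ be a solution of \eqref{pde}. By \eqref{first}, the cubic of the family \eqref{verra} is linear in $(\ell,\gamma)$ and independent of $\varepsilon$. By Lemmas \ref{vary} and \ref{new} and Proposition \ref{prolong}, these cubics fill $T^{(3)}$. Choose $\ell$ and $\gamma$ so that the cubic is $f_3$.

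By \eqref{D}, the row and column of $D_u$ indexed by $0$ are $O(|u|^2)$, and their common entry is $O(|u|^3)$. Differentiating \eqref{verra}, we get
\[
\frac{\partial F_u}{\partial\varepsilon}=\tfrac12\big((1-\gamma D_u\Pi)^{-1}\hat z\big)_0^2=\tfrac12p^2+O(|u|^3),
\]
\[
\frac{\partial\log\mu}{\partial\varepsilon}=\tfrac\gamma2\big(D_u(1-\gamma\Pi D_u)^{-1}\big)_{00}=O(|u|^3).
\]
By Lemma \ref{vary}, changing $\varepsilon$ adds an arbitrary multiple of $\rho(p^4)$ to the quartic term of the prepotential. These multiples fill $T^{(4)}$, so by Lemma \ref{unique} we can also match $f_4$. Finally $T^{(k)}=0$ for $k\ge5$, so the two prepotentials coincide.
\end{proof}

\begin{thebibliography}{CFNP}

\bibitem[AGG]{AGG} R. Aguilar, M. Green, P. Griffiths, \emph{Infinitesimal invariants of mixed Hodge structures}, arXiv:2406.17118.

\bibitem[Be]{Be} A. Beauville, \emph{Vector bundles on the cubic threefold}, Contemp. Math. 312 (2002), 71--86.

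\bibitem[Bo]{Bo} R. Bott, \emph{Homogeneous vector bundles}, Ann. of Math. 66 (1957), 203--248.

\bibitem[CG]{CG} J. Carlson, P. Griffiths, \emph{Infinitesimal variations of Hodge structure and the global Torelli problem}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, 51--76.

\bibitem[CFNP]{CFNP} E. Colombo, P. Frediani, J.C. Naranjo, G.P. Pirola, \emph{On the local geometry of the moduli space of $(2,2)$-threefolds in $\mathcal A_9$}, arXiv preprint, 2023.

\bibitem[DK]{DK} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: intermediate Jacobians}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020), arXiv:2002.05620.

\bibitem[Do]{Do} R. Donagi, \emph{Generic Torelli for projective hypersurfaces}, Compositio Math. 50 (1983), 325--353.

\bibitem[DM]{DM} R. Donagi, E. Markman, \emph{Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math. 1620, Springer, 1996, 1--119.

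\bibitem[Fr]{Fr} D. Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys. 203 (1999), 31--52.

\bibitem[Gre]{Gr} M. Green, \emph{The period map for hypersurface sections of high degree of an arbitrary variety}, Compositio Math. 55 (1985), 135--156.

\bibitem[Gri]{Gf} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969), 460--541.

\bibitem[Hu]{Hu} J. Hurtubise, \emph{Integrable systems and algebraic surfaces}, Duke Math. J. 83 (1996), 19--50.

\bibitem[IKKR]{IKKR} A. Iliev, G. Kapustka, M. Kapustka, K. Ranestad, \emph{Hyper-K\"ahler fourfolds and Kummer surfaces}, Proc. Lond. Math. Soc. 115 (2017), 1276--1316.

\bibitem[IM1]{IM1} A. Iliev, L. Manivel, \emph{Prime Fano threefolds and integrable systems}, Math. Ann. 339 (2007), 937--955.

\bibitem[IM2]{IM2} A. Iliev, L. Manivel, \emph{Cubic hypersurfaces and integrable systems}, Amer. J. Math. 130 (2008), 1445--1475.

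\bibitem[IM3]{IM3} A. Iliev, L. Manivel, \emph{Fano manifolds of degree ten and EPW sextics}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011), 393--426.

\bibitem[IP]{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[LSV]{LSV} R. Laza, G. Sacc\`a, C. Voisin, \emph{A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold}, Acta Math. 218 (2017), 55--135.

\bibitem[M1]{M1} D. Markushevich, \emph{Lagrangian families of Jacobians of genus 2 curves}, J. Math. Sci. 82 (1996), 3268--3284.

\bibitem[M2]{M2} D. Markushevich, \emph{An integrable system of K3-Fano flags}, Math. Ann. 342 (2008), 145--156.

\bibitem[Sa]{Sa} J. Sawon, \emph{Lagrangian fibrations by Prym varieties}, arXiv:1905.03385.

\bibitem[St]{St} J. Steenbrink, \emph{Intersection form for quasi-homogeneous singularities}, Compositio Math. 34 (1977), 211--223.

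\end{thebibliography}

\end{document}
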